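\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}
\def\D{{\mathbb D}}\def\K{{\mathbb K}}
\def\bG{{\bf G}}\def\bH{{\bf H}}\def\bX{{\bf X}}\def\bB{{\bf B}}
\def\bQ{{\bf Q}}\def\bL{{\bf L}}\def\bU{{\bf U}}\def\bT{{\bf T}}
\def\fa{{\mathfrak a}}\def\fb{{\mathfrak b}}\def\fe{{\mathfrak e}}
\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}\def\fk{{\mathfrak k}}
\def\fl{{\mathfrak l}}\def\fm{{\mathfrak m}}\def\fn{{\mathfrak n}}
\def\fq{{\mathfrak q}}\def\fu{{\mathfrak u}}
\def\cA{{\cal A}}\def\cC{{\cal C}}\def\cE{{\cal E}}\def\cH{{\cal H}}
\def\cM{{\cal M}}\def\cN{{\cal N}}\def\cP{{\cal P}}\def\cS{{\cal S}}
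\def\cT{{\cal T}}\def\cU{{\cal U}}\def\cV{{\cal V}}
\def\gl{\lambda}\def\gs{\sigma}\def\ch{{\sf c}}
\def\Re{{\rm Re}\,}\def\Im{{\rm Im}\,}
\def\Ad{{\rm Ad}}\def\Hom{{\rm Hom}}\def\Ind{{\rm Ind}}\def\pr{{\rm pr}}
\def\inp#1#2{\langle#1,#2\rangle}

\begin{document}
\title{The discrete series\\ for a spherical homogeneous space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a translation principle for the eigenspaces of the invariant
differential operators on a real form of a unimodular spherical homogeneous
variety. It is valid up to and including the walls of finitely many cones
with vertex at the origin. From it we derive the analogue of the theorem of
Oshima and Matsuki. The parameters of the discrete series are real and
regular, the square integrable eigenspaces are direct sums of derived functor
modules in the weakly fair range, and these modules form finitely many
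coherent families. The result extends to the twisted discrete series that
enter the Plancherel decomposition. Along the way we obtain a version for
spherical varieties of Kostant's theorem on the spherical principal series.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we describe the discrete series for a real form $X=G/H$ of a
spherical homogeneous variety. Thus $G$ consists of the real points of a
connected reductive algebraic group, and the complexification of $H$ has an
open orbit on the complex flag variety. We assume that $X$ has an invariant
measure, but not that $H$ is reductive. The class includes the algebraic
symmetric spaces, the Gross--Prasad spaces, and all their boundary
degenerations.

For a symmetric space the discrete series was constructed by
M.~Flensted-Jensen \cite{FJ} and classified by T.~Oshima and T.~Matsuki
\cite{OM}. The classification has two parts. First, the eigenvalues of the
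algebra $\D$ of invariant differential operators on the discrete series are
real and regular. This is a key input in the proof of the Plancherel formula
by E.P.~van den Ban and H.~Schlichtkrull, see \cite{BS}, Thm.~16.1. Secondly,
each square integrable eigenspace is a direct sum of derived functor modules
$A_\fq(\gl)$, over a set of $\fq$ that does not depend on $\gl$; see also
\cite{V88}.

For spherical spaces, P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull
\cite{DKKS} have reduced the spectrum of $L^2(X)$ to the twisted discrete
series of the boundary degenerations of $X$, following the strategy of
Y.~Sakellaridis and A.~Venkatesh \cite{SV}. The twisted discrete series
themselves are left undetermined. Two general results about them are closest
to the present paper. Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS}
proved that the real parts of their infinitesimal characters lie in a
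lattice, and asked to what extent the discrete series is cohomologically
induced. B.~Harris and Y.~Oshima \cite{HO} identified, for a much larger class
of spaces, those representations in the support of $L^2(X)$ whose parameter is
far from the root hyperplanes. The other parameters are the subject of their
Question~2 and of a conjecture of T.~Kobayashi, \cite{Ko22}, \S3. Individual
non-symmetric spaces have been treated by branching and by theta
correspondence, see for instance \cite{Ko94}, \cite{GG}.

Let us first describe the results. The characters of $\D$ are parametrized by
a vector space $\fb^*_\C$ modulo the little Weyl group $W_X$. Its real form
$\fb^*$ is spanned by the weight lattice $\Xi$ of $X$. Let $\cE_\gl(X)$ be the
space of smooth eigenfunctions with parameter $\gl$. We divide $\fb^*$ into
finitely many chambers by hyperplanes through the origin. Assume that
$\mu\in\Xi$ lies deep in a chamber and that $\Re\gl$ lies anywhere in its
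closure. Theorem \ref{t:transl} asserts that a differential operator gives an
isomorphism
\begin{equation}\label{e:i1}
\cE_\gl(X)\simeq\pr_\gl\bigl(\cE_{\gl+\mu}(X)\otimes F\bigr).
\end{equation}
Here $F$ is the finite dimensional representation of extremal weight $-\mu$,
and $\pr_\gl$ is the projection according to infinitesimal character.

Let $L^2(X)_\gl$ be the space of $K$-finite square integrable eigenfunctions.
Our main result, Theorem \ref{t:main}, asserts that it vanishes unless $\gl$
is real, is regular for $W_X$, and lies in one of finitely many cosets of
$\Xi$. Moreover, each chamber and each coset determine finitely many
parabolic subalgebras $\fq_j$, stable under the Cartan involution, such that
\begin{equation}\label{e:i2}
L^2(X)_\gl\simeq\bigoplus_j A_{\fq_j}(\gs_{j,\gl})
\end{equation}
for every $W_X$-regular $\gl$ that lies in the coset and in the closure of the
chamber. The $\gs_{j,\gl}$ are unitary characters in the weakly fair range,
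with $\gs_{j,\gl+\nu}=\gs_{j,\gl}e^\nu$. The theorem is proved for twisted
discrete series as well, with the twisting character outside finitely many
hyperplanes. It therefore identifies the representations in the Plancherel
decomposition, see Theorem \ref{t:planch}.

We do not compute the finite index sets in (\ref{e:i2}); the theorem shows
that each of them can be read off at a single large parameter. Nor do we treat
real spherical spaces whose complexification is not spherical.

We now outline the proof. Sections \ref{s:not}--\ref{s:asym} contain
preparations. In Section \ref{s:open} we define the operator in (\ref{e:i1}).
It depends polynomially on $\gl$, and it is enough to show that it is
invertible at the generic points of certain hyperplanes. In Section
\ref{s:asym} we determine the effect of such operators on asymptotic
exponents.

The central point is to locate the hyperplanes on which invertibility can
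fail. This algebraic question is settled in Section \ref{s:hardy} by analysis
on the complexification of $X$, viewed as a real manifold. A failure of
invertibility would produce an eigenfunction there without its dominant
exponent, and we show that this contradicts a sharp inequality of Hardy type.
In Section \ref{s:transl} we deduce (\ref{e:i1}).

In Section \ref{s:coh} we recognize the representations with large parameter,
and in Section \ref{s:ds} we translate back. The idea of moving a discrete
series representation away from the origin, while following its exponents, is
taken from \cite{KKOS2}, where it is carried out for the group. The operators
in (\ref{e:i1}) play a role similar to that of the shift operators of
E.~Opdam \cite{Op}.

\section{Notation and preliminaries}\label{s:not}

Throughout, $\bG$ is a connected reductive group and $\bH$ an algebraic
subgroup, both defined over $\R$ and identified with their complex points.
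Their Lie algebras are $\fg$ and $\fh$. We put $G=\bG(\R)$, let $H$ be an open
subgroup of $\bH(\R)$, and write $X=G/H$ and $\bX=\bG/\bH$. We assume that
$\bX$ is spherical and that $X$ has an invariant measure. Then a power of the
canonical bundle of $\bX$ has a non-zero invariant section $\omega$. Moreover,
$\bX$ is quasi-affine, because the identity component $\bH_e$ is normal in the
stabilizer of a vector in $\wedge^{\dim\fh}\fg$.

Let $\bB$ be a Borel subgroup, $\bX^\circ$ its open orbit, and
$\bQ=\bL\bU$ the stabilizer of $\bX^\circ$. By the local structure theorem,
there is a point $x_0\in\bX^\circ$ whose stabilizer $\bL_0$ in $\bQ$ satisfies
$[\bL,\bL]\subset\bL_0\subset\bL$. Thus
$\bX^\circ\simeq\bU\times\bL/\bL_0$. In arguments that do not involve the real
structure we assume that $\bH$ is the stabilizer of $x_0$.

Let $\bT\subset\bB\cap\bL$ be a maximal torus, with Weyl group $W$. Let $\Xi$
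be the character lattice of the torus $\bL/\bL_0$ and $\fb^*$ its real span.
We fix an inner product on the real span of the characters of $\bT$, invariant
under $W$ and the Galois action. The half sums of positive roots in $\bU$ and
$\bL$ are denoted by $\rho_Q$ and $\rho_L$. For $\nu\in\Xi$ let $f^\nu$ be the
$\bB$-eigenfunction on $\bX^\circ$ of weight $\nu$ with $f^\nu(x_0)=1$. For
$\nu\in\fb^*_\C$ we use $f^\nu$ as a formal power. Let $\Gamma\subset\fb^*$ be
the cone spanned by the $\nu\in\Xi$ for which $f^\nu$ is regular on $\bX$. It
consists of dominant weights.

\begin{lemma}\label{l:rho}
The element $\rho_Q$ is an interior point of $\Gamma$.
\end{lemma}

\begin{proof}
Take a basis of ${\rm Lie}\,\bU$ and a basis of a complement of $\fl_0$ in
$\fl$, and evaluate $\omega$ on the corresponding vector fields. This gives a
regular $\bB$-eigenfunction $f$ whose weight is a positive multiple of
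$\rho_Q$. It vanishes exactly off $\bX^\circ$. Hence, for each $\nu\in\Xi$,
the function $f^kf^\nu$ is regular for large $k$.
\end{proof}

We put $e_\gl=f^{\gl-\rho_Q}$ and $R=\C[\fb^*_\C]$, and we denote by $\D$ the
algebra of invariant differential operators on $\bX$. We need the following
results of Knop, \cite{K90}, \cite{K94a}, \cite{K94b}.
\begin{enumerate}
\item[(K1)] The formula $ze_\gl=z(\gl)e_\gl$ defines an isomorphism
$\D\simeq R^{W_X}$. Here $W_X$ is a finite reflection group preserving $\Xi$.
Its elements are restrictions of elements of $W$ that fix $\rho_L$.
\item[(K2)] The symbol map gives ${\rm gr}\,\D=\C[T^*\bX]^{\bG}$. The resulting
morphism $T^*\bX\to\fb^*_\C/W_X$ is flat, with irreducible generic fibers. The
$\bG$-translates of the graphs of $d\log f^\gl$, $\gl\in\fb^*_\C$, are dense
in $T^*\bX$.
\end{enumerate}
A joint eigenfunction with eigenvalues $z(\gl)$ is said to have parameter
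$\gl$. Its infinitesimal character is $\gl+\rho_L$, and $\pr_\gl$ denotes the
projection onto this generalized infinitesimal character. The interior points
of $\Gamma$ have centralizer $\bL$. Hence $\Gamma$ lies in a single closed
chamber of $W_X$, which we call dominant.

Transposition with respect to the invariant volume satisfies
\begin{equation}\label{e:transp}
z^t(\gl)=z(-\gl).
\end{equation}
Indeed, on $\bX^\circ$ the operator $z$ is given by the right action of the
enveloping algebra of $\bQ$. Transposition preserves the ideal generated by
${\rm Lie}\,\bU$, and $e_\gl e_{-\gl}$ times the invariant volume is the
product of the invariant volumes of $\bU$ and $\bL/\bL_0$.

Put $\cU=U(\fg)/U(\fg)\fh$. This is a $(\fg,\bH)$-module and a right module
over $\cU^{\bH}=\D$. For a finite dimensional $\bG$-module $F$ with basis
$v_i$ we put $\cA_F=(\cU\otimes F)^{\bH}$. An element $D=\sum u_i\otimes v_i$
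of $\cA_F$ is an equivariant differential operator from functions to
$F$-valued functions,
$$
D\varphi(g)=\sum_i R_{u_i}\varphi(g)\,gv_i .
$$
We call the $u_i\in\cU$ the \emph{coefficients} of $D$, and the scalar
operators $v^*\circ D$, $v^*\in F^*$, its \emph{components}. Every algebraic
differential operator on $\bX$ is a component of some $D$. Composition makes
$\cA_F$ a $\D$-bimodule. For $D'\in\cA_{F^*}$, composition and contraction
give an element $D'D\in\D$.

\begin{lemma}\label{l:norm}
Let $\gl\in\fb^*_\C$ and $\mu\in\Xi$, and assume that $\Re\gl$ and $\mu$ lie in
a common closed chamber of $W$. Let $F$ be irreducible of extremal weight
$-\mu$.
\begin{enumerate}
\item[(a)] If $\nu$ is the highest weight of an $\bL$-type of $F$ and
$\gl+\mu+\nu+\rho_L$ belongs to $W(\gl+\rho_L)$, then $\nu=-\mu$.
\item[(b)] If $\nu$ is a weight of $F^*$, $w\in W$ and $w\gl+\nu=\gl+\mu$, then
$\nu=\mu$.
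\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $\beta=\mu+\nu$ is a sum of roots that are positive for the common
chamber, and it is dominant for $\bL$. Hence
$|\Re\gl+\rho_L+\beta|^2\geq|\Re\gl+\rho_L|^2+|\beta|^2$, so that $\beta=0$. In
(b), both $\Re\gl-w\,\Re\gl$ and $\mu-\nu$ lie in the cone spanned by these
positive roots, and their sum is zero.
\end{proof}

Part (a) is the familiar argument behind the weakly fair range, see
\cite{V84}. In what follows, a point of a variety is called \emph{very general}
if it avoids a suitable countable union of proper subvarieties.

\section{Functions on the open orbit}\label{s:open}

The differential operators on $\bX$ act on
$$
\cN_\gl=\C[\bX^\circ]e_\gl=\bigoplus_{\nu\in\Xi}\C[\bU]e_{\gl+\nu}.
$$
We give the summand with index $\nu$ the degree $\inp\nu{\rho_Q}$, and filter
$\cN_\gl$ by increasing degree. Let $\cM_\gl$ be the dual, in the parabolic
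category $\cal O$ for $\bQ$, of the generalized Verma module of highest weight
$\gl-\rho_Q$. Its socle is simple and contains the highest weight vector.

\begin{lemma}\label{l:filt}
\
\begin{enumerate}
\item[(a)] The filtration is stable under $\fg$ and $\D$. The graded module is
$\bigoplus_\nu\cM_{\gl+\nu}$, and $z\in\D$ acts on $\cM_{\gl+\nu}$ by
$z(\gl+\nu)$. The action of $\D$ on $\cN_\gl$ is locally finite.
\item[(b)] For very general $\gl$, the module $\cN_\gl$ is the direct sum of
the simple modules $U(\fg)e_{\gl+\nu}$. The components of $D\in\cA_F$ map
$U(\fg)e_\gl$ into the sum of those for which $\nu$ is a weight of $F^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $\fh$ is the sum of $\fl_0$ and the graph of a linear map from the
opposite nilradical to ${\rm Lie}\,\bQ$. Conjugation by $t\in\bT$ multiplies
the entries of this map by $t^\beta$, with $\inp\beta{\rho_Q}>0$. Thus, up to
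terms of negative degree, the vector fields from $\fg$ on $\bX^\circ$ are
those of $\bG/\bL_0\bar\bU$. This proves (a) for $\fg$.

For very general $\gl$ the $\cM_{\gl+\nu}$ are simple, with distinct
infinitesimal characters. This gives the decomposition in (b), and $z$ acts on
its summands by $z(\gl+\nu)$. The description of the action of $\D$ in (a)
follows by specialization. The action is locally finite since the filtration
steps have finite dimensional weight spaces.

Finally, $De_\gl$ is a $\bQ$-eigenvector of weight $\gl-\rho_Q$ in
$\cN_\gl\otimes F$. Evaluation at $x_0$ identifies the space of such
eigenvectors with $F^{\bL_0}$. A vector $v$ of weight $-\nu$ corresponds to
the function
\begin{equation}\label{e:vec}
ulx_0\mapsto e_{\gl+\nu}(lx_0)\,uv\qquad(u\in\bU,\ l\in\bL).
\end{equation}
Hence $z$ acts triangularly on this space, with diagonal entries $z(\gl+\nu)$,
and the last assertion follows.
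\end{proof}

Put $\cU_R=\cU\otimes_\D R$. For an $R$-algebra $A$ we write
$\cU_A=\cU_R\otimes_RA$, and $\cU_\gl$ is the fiber at $\gl$. Let $\K$ be the
fraction field of $R$. We view $e_\gl$ as a function on $\bQ\bH$ and put
$\cP_R=\C[\bQ\backslash\bQ\bH]\otimes Re_\gl$. This is a $(\fg,\bH)$-module for
the right regular action.

\begin{prop}\label{p:U}
The $R$-module $\cU_R$ is free, and $u\mapsto R_ue_\gl$ embeds it into
$\cP_R$. There is a finite set $\Theta$ of non-zero rational linear forms on
$\fb^*$ with the following property. If $R'$ is obtained from $R$ by inverting
all $\theta-c$, with $\theta\in\Theta$ and $c\in\Q$, then $\cU_{R'}=\cP_{R'}$.
Moreover, $\cU_\K$ is simple.
\end{prop}

\begin{proof}
By (K2), the graded module ${\rm gr}\,\cU=\C[\fh^\perp]$ is flat, hence free,
over ${\rm gr}\,\D$. Thus $\cU$ is free over $\D$, and $\cU_R$ over $R$. The
symbol of a non-zero $u\in\cU_R$, for the total degree, is a non-zero function
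on $\fh^\perp\times_{\fb^*_\C/W_X}\fb^*_\C$. The part of top degree in $\gl$ of
$e_\gl^{-1}R_ue_\gl$ at $g$ is the value of this symbol at
$(g^{-1}d\log f^\gl(gx_0),\gl)$. By (K2) the variety
$T^*\bX\times_{\fb^*_\C/W_X}\fb^*_\C$ is reduced and irreducible, and the
$\bG$-translates of these points are dense in it. Hence $R_ue_\gl\neq0$.

The module $\cP_R$ is the space of sections of a family $j_*{\cal O}e_\gl$ of
twisted ${\cal D}$-modules on $\bB\backslash\bG$, where $j$ is the inclusion of
the open $\bH$-orbit. Locally $f^\gl=\prod\varphi_i^{l_i(\gl)}$, where the
$\varphi_i$ define the boundary divisors. The $l_i$ are rational linear forms
with $l_i(\rho_Q)>0$. By \cite{Sa} and \cite{Gy}, the $\varphi_i$ have a
Bernstein--Sato polynomial which is a product of factors $\sum a_it_i+a_0$,
with non-negative rational coefficients. Let $\Theta$ consist of the resulting
forms $\sum a_il_i$, for a finite affine cover, and of the coroots of the
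roots in $\bU$.

Over $R'$ our sheaf is then generated by $e_\gl$. So it is coherent, and
$\cP_{R'}$ is finitely generated over $U(\fg)\otimes R'$. Over the algebraic
closure of any residue field of $R'$ the sheaf is simple, and $\gl+\rho_L$ is
regular and integrally dominant. By the theorem of Beilinson and Bernstein
\cite{BB}, all fibers of $\cP_{R'}$ are simple. Therefore all fibers of the
finitely generated module $\cP_{R'}/\cU_{R'}$ vanish. If this module were not
zero, its fiber at a prime minimal over its annihilator in $R'$ would not be
zero either.
\end{proof}

We are free to enlarge $\Theta$, and we assume that it is stable under
$\pm W_X$.

\begin{cor}\label{c:b}
For each $\nu\in\Xi$ there is a product $b$ of factors $\theta-c$ as above
such that, if $b(\gl)\neq0$, a differential operator on $\bX$ maps $e_\gl$ to
$e_{\gl+\nu}$.
\end{cor}

\begin{proof}
Invariants commute with flat base change. Hence the proposition shows that
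$D\mapsto De_\gl(x_0)$ is an isomorphism
\begin{equation}\label{e:ev}
\cA_F\otimes_\D R'=(\cP_{R'}\otimes F)^{\bH}\simeq F^{\bL_0}\otimes R'.
\end{equation}
Take $F$ with an extremal vector $v$ of weight $-\nu$, and clear denominators
in the preimage of $v$. The component of (\ref{e:vec}) along $v$ is
$e_{\gl+\nu}$.
\end{proof}

Let $\mu\in\Xi$ and let $F$ be irreducible of extremal weight $-\mu$. We define
$$
\cS_\mu=\{S\in\cA_F\otimes_\D R\mid zS=z(\gl+\mu)S\ \mbox{ for all }z\in\D\}.
$$
By (\ref{e:ev}) and Lemma \ref{l:filt} this $R$-module has rank one. It is the
kernel of a map between free modules, so it is reflexive, hence free. We fix a
generator $S_\mu$ and call it the \emph{shift operator}.

Let $\cU^\mu_R$ be defined like $\cU_R$, with $z$ acting on $R$ by
$z(\gl+\mu)$. The elements of $\cS_\mu$ correspond to the $R$-linear
$(\fg,\bH)$-maps $\cU^\mu_R\otimes F^*\to\cU_R$. Let $\Phi_\mu$ be the map
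corresponding to $S_\mu$. Its image is generated by the coefficients of
$S_\mu$, and on invariants it is given by $D'\mapsto D'S_\mu$.

\section{Asymptotic expansions}\label{s:asym}

We now take the real structure into account. Let $K$ be a maximal compact
subgroup and $P=MAN$ a minimal parabolic subgroup of $G$, adapted to $X$ as in
\cite{KKS}. We choose $\bB$ in the complexification of $P$, and $\bT\supset A$.
Let $x_1,\dots,x_k$ be the standard base points of the open $P$-orbits, and put
$\fa_X=\fa/\fa\cap\fh$. Elements of $\fa_X$ are linear forms on $\fb^*$.

Let $-\cC\subset\fa_X$ be the compression cone, and put $a_x=\exp(-x)$. We
enlarge $\Theta$ so that it contains a set of generators of $\cC$. The edge
$\fa_E$ of $\cC$ acts on $X$ from the right. Hence it is contained in $\D$, and
is fixed by $W_X$. For $\xi,\xi'\in\fa^*_{X\C}$ we write $\xi\preceq\xi'$ if
$\Re\xi\leq\Re\xi'$ on $\cC$.

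A Harish-Chandra module $V\subset C^\infty(X)$ is called \emph{moderate} if the
embedding extends continuously to its smooth globalization $V^\infty$. We use
the following facts; see \cite{KKSS1}, \cite{KKSS2} for (A1), and \cite{KKS},
\S\S6--8, for (A2) and (A3).
\begin{enumerate}
\item[(A1)] There is a compact set $\Omega\subset G$ such that the sets
$\Omega a_xx_i$, $x\in\cC$, cover $X$. Their volume is $O(e^{2\rho_Q(x)})$.
\item[(A2)] If $V$ is moderate, each $u\in V$ has convergent expansions
$$
u(ma_xx_i)=\sum_\xi p_{i,\xi}(m,x)\,e^{(\xi-\rho_Q)(x)}\qquad(m\in M)
$$
for $x$ deep in $\cC$. The coefficients are $M$-finite, and polynomial in $x$
of bounded degree. The $\xi$ that occur are called the \emph{exponents} of $V$.
They arise from a finite set by subtracting sums of spherical roots.
\item[(A3)] If all exponents are $\preceq\xi$, there are $d$ and a continuous
seminorm $s$ such that
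$|u(a_xx_i)|\leq s(u)(1+|x|)^de^{(\Re\xi-\rho_Q)(x)}$ for $u\in V^\infty$ and
$x\in\cC$. If $V$ transforms by a character under $A_E=\exp\fa_E$, then it is
square integrable modulo $A_E$ if and only if all its exponents have real part
zero on $\fa_E$ and negative on $\cC\setminus\fa_E$.
\end{enumerate}

For $x\in\cC$, the limit $\fh_x$ of $\Ad(a_{tx})\fh$ as $t\to\infty$ defines a
boundary degeneration $X_x$. It again satisfies our assumptions, with the same
$\bQ$ and $\fb^*$. Its edge is spanned by the smallest face of $\cC$ containing
$x$. Passage to the limit embeds $\D$ into the corresponding algebra for
$X_x$, compatibly with (K1), so that $W_{X_x}\subset W_X$. See \cite{KKS} and
\cite{DKS}, which also contain stronger forms of the next lemma.

\begin{lemma}\label{l:ray}
Let $V$ be moderate, let $x\in\cC$, and assume that all exponents are
$\preceq\xi$. Put $r_0=(\Re\xi-\rho_Q)(x)$. There are $\delta>0$ and a
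continuous seminorm $s$ such that, for $u\in V^\infty$,
$$
u(a_{tx}x_1)=\sum_{\Re r=r_0}e^{rt}p_r(t,u)+O(e^{(r_0-\delta)t}s(u)).
$$
The sum is finite, and the $p_r$ are polynomials in $t$ whose coefficients are
continuous $\fh_x$-invariant functionals of $u$.
\end{lemma}

\begin{proof}
Denote the left-hand side by $c_u(t)$. The convergence to $\fh_x$ is
exponentially fast. So (A3) gives $c_{Yu}=O(e^{(r_0-\delta)t}s(u))$ for
$Y\in\fh_x$. By (K1) for $X_x$, there is a monic polynomial $b$ with
$b(x)V^\infty\subset\fh_xV^\infty$, the inclusion being given by an identity in
$U(\fg)$ modulo the annihilator of $V$. Thus $b(d/dt)c_u$ satisfies an estimate
of the same form. Now use variation of constants and decrease $\delta$.
\end{proof}

The coefficients of the $p_r$ are called the \emph{leading terms} along $x$.

To each $u\in V$ we attach a formal series on each open $P$-orbit, by combining
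(A2) with Taylor expansion in the unipotent directions. This assignment
commutes with the differential operators on $\bX$. Each generalized
$\fa$-weight component of such a series is a finite sum. It belongs to a sum of
spaces $\cN_\kappa$, multiplied by polynomials in the $\log f^\nu$. Let
$\cV(V)$ be the $\fg$-module spanned by all these components. By analyticity,
$V$ and $\cV(V)$ are annihilated by the same differential operators. By the
definition of the compression cone, the action of $\fg$ on these series does
not increase exponents for $\preceq$.

\begin{lemma}\label{l:exp}
Let $V$ be moderate and let $D\in\cA_F$. Project $V$ to the generalized
$\D$-eigenspace with parameter $\gl$, apply the components of $D$, and project
to the generalized eigenspace with parameter $\gl'$. The resulting module is
moderate. Each of its exponents is $\preceq(\kappa+\nu)|_{\fa_X}$ for some
$\kappa\in W_X\gl$ and some weight $\nu$ of $F^*$, such that
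$\kappa+\nu\in W_X\gl'$ and $\kappa|_{\fa_X}$ is $\preceq$ an exponent of $V$.
\end{lemma}

\begin{proof}
The algebra $\D$ is finite over the center of $U(\fg)$. So the projections are
given by elements of $\D$, and the first assertion follows.

An element of $\cV(V)$ is a sum of derivatives at $t=0$ of families
$\varphi f^t$, $t\in\fb^*_\C$. Here $\varphi$ has no logarithms, and its
exponents are exponents of $V$. On these families our projections are induced
by the spectral projections $\pi_t,\pi_t'$ for the nearby eigenvalues, which
are holomorphic near $t=0$.

Let $t$ be very general. By Lemma \ref{l:filt}(b), $\varphi f^t$ is a sum of
elements of the simple modules $U(\fg)e_{\kappa+t}$. For each $\kappa$ that
occurs, $e_{\kappa+t}$ lies in $U(\fg)\varphi f^t$, so that $\kappa|_{\fa_X}$ is
$\preceq$ an exponent of $V$. The operator $\pi'_tD\pi_t$ retains only
$\kappa\in W_X\gl$, and maps into the $U(\fg)e_{\kappa+\nu+t}$ with
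$\kappa+\nu\in W_X\gl'$. Hence $f^{-t}\pi'_tD\pi_t(\varphi f^t)$ has only
exponents of the asserted kind. By continuity this holds for all small $t$,
and therefore for the derivatives at $0$.
\end{proof}

Complex conjugation, followed by an element centralizing $A$ that restores
$\bB$ and $\bT$, induces an orthogonal involution on weights. It preserves
$\fb^*$. We denote its negative by $\tau$. Then $\tau\gl=-\gl$ on $\fa_X$. If
$u$ has parameter $\gl$, then $\bar u$ has parameter $-\tau\bar\gl$.

\begin{lemma}\label{l:sym}
Let $V$ be moderate and square integrable modulo $A_E$. Then so is $\D V$, and
$\D$ acts semisimply on it. Each parameter $\gl$ that occurs satisfies
$\tau\bar\gl\in W_X\gl$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{l:exp} and (A3). By \cite{K94b},
each $z\in\D$ extends to a suitable equivariant compactification as a section
of the sheaf of algebras generated by the functions and $\fg$. Hence
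$z=\sum a_ju_j$ on $X$, with bounded functions $a_j$ and with $u_j\in U(\fg)$.
By convolution we obtain $A_E$-invariant cutoff functions with uniformly
bounded $U(\fg)$-derivatives. Using these we see that
$\int zu\,\bar v=\int u\,z^t\bar v$ on $X/A_E$, for $u,v\in\D V$. Thus $\D$
acts by commuting normal operators, and the last assertion follows from
(\ref{e:transp}).
\end{proof}

\section{A Hardy inequality and Kostant's theorem}\label{s:hardy}

In this section we apply Section \ref{s:asym} to $Z=\bG/\bH_e$, viewed as a
homogeneous space for the real group $\bG$. Now $K$ is a compact form of $\bG$,
and there is one open orbit of the minimal parabolic subgroup $\bB$. We take
$x_0$ to be its base point. We identify $\fa_Z$ with $\fb^*$ by the inner
product. Then $\cC$ is the dominant chamber, see \cite{K94a}. Parameters are
now pairs $(\kappa,\kappa')$, for the holomorphic and the antiholomorphic
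operators. Such a pair restricts to $\kappa+\kappa'$ on $\fa_Z$. In particular,
$\rho_Q$ is to be replaced by $2\rho_Q$ in (A1)--(A3).

Let $Y_j$ be an orthonormal basis of $i\fk$, acting by vector fields on $Z$.
Put $\nabla u=(Y_ju)_j$ and $\Delta=\sum Y_j^2$. On $K$-invariant functions
$\Delta$ is the Casimir operator. If such a function $u$ has real parameter
$(\gl,\gl)$, then
\begin{equation}\label{e:cas}
\Delta u=4(|\gl|^2-|\rho_Q|^2)u .
\end{equation}

For $\nu\in\Xi\cap\Gamma$, let $v$ be a non-zero $\bH$-fixed vector in the dual
of the module generated by $f^\nu$, and put $n_\nu(g)=\log\|gv\|$, for a
$K$-invariant norm. Up to sign, $Y_jn_\nu$ is the expectation of the Hermitian
operator $Y_j$ in the state $gv$, and $Y_j^2n_\nu$ is twice its variance. Hence
$\nabla n_\nu$ lies in the convex hull of the $K$-orbit of $\nu$, and
$$
\Delta n_\nu=2\bigl(|\nu|^2+2\inp\nu{\rho_Q}-|\nabla n_\nu|^2\bigr).
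$$
For $\nu\in\Gamma$ we choose $n_\nu$ as a non-negative linear combination of
these functions, corresponding to an expression of $\nu$. Then
\begin{equation}\label{e:n}
\inp{\nabla n_\nu}{\nabla n_{\nu'}}\leq\inp\nu{\nu'},\qquad
\Delta n_\nu\geq4\inp\nu{\rho_Q}\qquad(\nu,\nu'\in\Gamma).
\end{equation}

By Lemma \ref{l:rho} there is a basis $\beta_1,\dots,\beta_r$ of $\fb^*$,
consisting of rational interior points of $\Gamma$, with sum $\rho_Q$. We take
each $n_{\beta_i}$ proportional to a single $\log\|gv\|$, and put
$$
n=\sum_in_{\beta_i},\qquad q=|\rho_Q|^2-|\nabla n|^2
=\sum_{i,j}\bigl(\inp{\beta_i}{\beta_j}
-\inp{\nabla n_{\beta_i}}{\nabla n_{\beta_j}}\bigr).
$$
All terms of the last sum are non-negative. Call $\gamma=\sum a_i\beta_i$
\emph{small} if all $|a_i|\leq\frac12$, and in that case put
$N_\gamma=\sum a_in_{\beta_i}$. Then
\begin{equation}\label{e:small}
|\inp{\nabla N_\gamma}{\nabla N_{\gamma'}}-\inp\gamma{\gamma'}|\leq q/4
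\qquad(\gamma,\gamma'\mbox{ small}).
\end{equation}
For the other $\gamma\in\Gamma$ put $N_\gamma=n_\gamma$. In both cases,
\begin{equation}\label{e:N}
|\nabla N_\gamma|^2\leq|\gamma|^2+q,\qquad
N_\gamma(ga_xx_0)=\inp\gamma x+O(1)\quad(g\in\Omega,\ x\in\cC).
\end{equation}
The second relation is the description of the compression cone by spherical
vectors, see \cite{KKS}, \S3.1.

\begin{lemma}\label{l:hardy}
Let $u$ satisfy (\ref{e:cas}), and let $\varphi$ be a real Lipschitz function
with compact support. Then
$$
\int_Z4(|\gl|^2+q)\,\varphi^2|u|^2\leq\int_Z|\nabla\varphi|^2|u|^2 .
$$
\end{lemma}

\begin{proof}
Put $w=\varphi u$. Expanding $\int|\nabla w+2w\nabla n|^2\geq0$ and using
(\ref{e:n}), we find
$$
\int|\nabla w|^2\geq\int(2\Delta n-4|\nabla n|^2)|w|^2
\geq\int4(|\rho_Q|^2+q)|w|^2 .
$$
On the other hand,
$\int|\nabla w|^2=\int|\nabla\varphi|^2|u|^2-\int\varphi^2\bar u\Delta u$.
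\end{proof}

\begin{prop}\label{p:kostant}
Let $\gl\in\fb^*$ be dominant, and either sufficiently close to $0$ or in the
interior of $\Gamma$. Assume that $\gl$ lies on at most one wall of the
dominant chamber. If it lies on none, put $I_\gl=\C e_\gl$. If it lies on the
wall $\gs^\perp$, with $\gs$ a spherical root, put
$I_\gl=\C e_\gl+\C e_\gl\log f^\gs$.

If $D\in\cA_F$ does not annihilate $I_\gl$, then its coefficients generate the
$\fg$-module $\cU_\gl$.
\end{prop}

\begin{rem}
For a symmetric space this corresponds to Kostant's theorem that
$\cU_\gl$ has the spherical principal series constituent as its unique simple
quotient, see \cite{Kos}. The use of exponential weights in the proof is the
method of S.~Agmon \cite{Ag}.
\end{rem}

\begin{proof}
Assume that the coefficients do not generate. Then they vanish in a simple
quotient $E$ of $\cU_\gl$. Let $\eta\in E$ be the image of $1$. We shall show
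that $DI_\gl=0$.

\smallskip\noindent{\it Step 1: construction of an eigenfunction.}
The module $E$ has real infinitesimal character. By \cite{BB} it is the space
of sections of a simple $\bH_e$-equivariant twisted ${\cal D}$-module on the
flag variety, with real dominant twist. There are finitely many orbits. So this
${\cal D}$-module is regular holonomic, and is the minimal extension of a
twisted local system with unitary monodromy. Hence it has a non-degenerate
sesquilinear pairing with itself, with values in distributions, see \cite{Ka}
and \cite{SchV}. As $\eta$ generates, its pairing with itself is a non-zero
distribution vector of a spherical principal series of $\bG$. Let $u$ be its
Poisson transform. By dominance, $u\neq0$, see \cite{He}.

The function $u$ is $K$-invariant, and is annihilated on the right by the
annihilator of $\eta$ and by its complex conjugate. Thus $u$ generates a
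moderate module $V$ on $Z$, with parameter $(\gl,\gl)$ and with $DV=0$. Since
$w\gl\preceq\gl$ for $w\in W_X$, all exponents of $V$ are $\preceq2\gl$, by
Lemma \ref{l:exp}.

Suppose that there are terms with exponent of real part $2\gl$, and let $d$ be
their maximal logarithmic degree. Apply Lemma \ref{l:filt}(a) to the
complexification of $Z$. The parts of top degree and logarithmic degree $d$ of
the elements of $\cV(V)$ form a non-zero submodule of a sum of dual generalized
Verma modules. It therefore contains a highest weight vector. No terms of lower
degree have the same weight. So $\cV(V)$ contains a function
$e_\kappa\bar e_{\kappa'}p$, where $p$ is a polynomial of degree $d$ in the
$\log|f^\nu|$ and $\Re(\kappa+\kappa')=2\gl$. The eigenequations force
$\kappa=\kappa'=\gl$, and force $p$ to be harmonic for the stabilizer of $\gl$
in $W_X$. Thus $p$ is constant if $\gl$ is regular, and affine in
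$\log|f^\gs|$ otherwise. Also $|e_\gl|^2\in\cV(V)$, by the action of $\fa$.

Since $D$ is holomorphic and annihilates $\cV(V)$, it now suffices to show that
such terms exist, and that $d=1$ if $\gl$ lies on a wall.

\smallskip\noindent{\it Step 2: some exponent $\xi$ satisfies
$\inp{\Re\xi}\gl=2|\gl|^2$.}
This is clear if $\gl=0$. Let $\gl\neq0$ and assume the contrary. Then the
leading terms along $\gl$ vanish on $V$, hence on $V^\infty$. By (A3),
$$
|u(ga_xx_0)|\leq C(1+|x|)^{d'}e^{2\inp{\gl-\rho_Q}x}\qquad(g\in\Omega,\ x\in\cC).
$$
By Lemma \ref{l:ray} and the moderate growth of $V^\infty$, this holds with an
extra factor $e^{-\delta|x|}$ in a conic neighborhood of $\gl$. If $x\neq0$ is
not a positive multiple of $\gl$, there are $\gamma$ arbitrarily close to $\gl$
with $|\gamma|<|\gl|$ and $\inp\gamma x>\inp\gl x$. By compactness we find
finitely many $\gamma_j$ close to $\gl$, with $|\gamma_j|\leq c<|\gl|$, such
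that $\psi=2\max_jN_{\gamma_j}$ satisfies
$$
|e^{-\psi}u|(ga_xx_0)\leq Ce^{-2\inp{\rho_Q}x-\delta'|x|}
$$
for some $\delta'>0$. By (A1), $e^{-\psi}u$ is square integrable. Apply Lemma
\ref{l:hardy} to $\varphi=\chi e^{-\psi}$, where the cutoff function $\chi$
tends to $1$ and $\nabla\chi$ tends to $0$ uniformly. By (\ref{e:N}) we have
$|\nabla\psi|^2\leq4(c^2+q)$. We obtain $|\gl|\leq c$, a contradiction.

If $\gl$ is regular, it is interior to $\cC$. Then $\Re\xi=2\gl$, and the proof
is complete.

\smallskip\noindent{\it Step 3: the logarithm on a wall.}
Let $\gl\in\gs^\perp$, and assume that no term with exponent of real part
$2\gl$ has a logarithm. Let $Y$ be the boundary degeneration of $Z$ along
$\gl$. Its cone is the half space $\gs\geq0$, with edge $\gs^\perp$; let $A_\gs$
be the corresponding group. By Step 2 there is a non-zero leading term along
$\gl$. Applying elements of the edge to it we obtain an eigenfunctional. It
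carries $u$ to a non-zero $K$-invariant solution $u_Y$ of (\ref{e:cas}) on $Y$,
which transforms by a character under $A_\gs$. By our assumption and Lemma
\ref{l:ray}, applied on $Y$ along $\gs$,
$$
|u_Y(ga_xx_0)|\leq Ce^{2\inp{\gl-\rho_Q}x}\qquad(g\in\Omega,\ \inp\gs x\geq0).
$$

We now use the functions $N_\gamma$ and $q$ of $Y$. The point $\gl$ is not
interior to $\Gamma$, so it is close to $0$, and we may assume that it is small
for $Y$. After rescaling, so is $\gs$. Put $w=e^{-2N_\gl}u_Y$. The density
$|w|^2dy$ is $A_\gs$-invariant. By (A1), its integral over the compact set
$\{N_\gs\leq2T\}/A_\gs$ is $O(T)$.

Take $\chi=\chi_0(N_\gs/T)$, where $\chi_0$ equals $1$ on $]-\infty,1]$ and $0$
on $[2,\infty[$. The proof of Lemma \ref{l:hardy} applies on $Y/A_\gs$ to
$\varphi=\chi e^{-2N_\gl}$, since all densities in it are $A_\gs$-invariant. It
gives
$$
\int4(|\gl|^2+q)\chi^2|w|^2\leq\int|\nabla\chi-2\chi\nabla N_\gl|^2|w|^2 .
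$$
As $\inp\gs\gl=0$, it follows from (\ref{e:small}) that
$$
|\nabla\chi-2\chi\nabla N_\gl|^2\leq(4|\gl|^2+2q)\chi^2+CT^{-2}.
$$
Hence $\int q\chi^2|w|^2=O(T^{-1})$. Since $u_Y$ is analytic, $q=0$.

It follows that $|\nabla n_{\beta_1}|=|\beta_1|$. So the spherical vector
defining $n_{\beta_1}$ is an extremal weight vector, and it defines an
equivariant map $Y\to\bG/\bar\bQ$. Since $\beta_1$ is an interior weight, the
preimage of the big cell is the open $\bB$-orbit. The fibers are therefore
tori, on which unipotent groups act trivially. Thus $Y$ is horospherical. This
is absurd, as $Y$ has the spherical root $\gs$.
\end{proof}

\section{The translation principle}\label{s:transl}

We fix a constant $C_X>0$, which will be taken large in terms of $\bX$ and
$\Theta$ only.

\begin{defi}
A pair $(\gl,\mu)\in\fb^*_\C\times\Xi$ is called \emph{outward} if, for all
$\theta\in\Theta$,
$$
\theta(\Re\gl)>0\ \Rightarrow\ \theta(\mu)>0,\qquad
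\theta(\Im\gl)=0\ \Rightarrow\ |\theta(\mu)|\geq C_X .
$$
\end{defi}

This notion is invariant under $\pm W_X$. An outward pair satisfies the
hypothesis of Lemma \ref{l:norm}. Moreover, $\gl+\mu$ has centralizer $\bL$,
and hence trivial stabilizer in $W_X$. In the rest of the paper $F$ is
irreducible of extremal weight $-\mu$.

\begin{thm}[Translation principle]\label{t:transl}
Let $(\gl_0,\mu)$ be outward. Then $S_\mu(\gl_0)$ is an isomorphism of
$G$-modules
$$
\cE_{\gl_0}(X)\to\pr_{\gl_0}\bigl(\cE_{\gl_0+\mu}(X)\otimes F\bigr).
$$
Its inverse is given by an operator from $\cA_{F^*}$, followed by contraction.
\end{thm}

We first construct an operator with a non-zero top coefficient along a
hyperplane.

\begin{lemma}\label{l:top}
Let $(\gl_0,\mu)$ be outward. Let $\cH=\{\theta=c\}$ contain $\gl_0$, where
$\theta\in\Theta$ and $c\geq0$. Assume that $\theta(\mu)>0$ and that $\theta$
takes a positive value on $\Gamma$. Let $\gl\in\cH$ be very general.
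\begin{enumerate}
\item[(a)] If $\nu\in\Xi\setminus\{\mu\}$ and $\gl+\nu\in W_X(\gl+\mu)$, then
$\inp\nu{\rho_Q}<\inp\mu{\rho_Q}$. If $\nu$ is also a weight of $F^*$, then
$\cH$ is the fixed hyperplane of a reflection $s\in W_X$, and $\nu=s\mu$.
\item[(b)] Let $\pi:\cN_\gl\to\cM_{\gl+\mu}$ be the projection to the
generalized eigenspace with parameter $\gl+\mu$, followed by passage to the top
degree. There is $D\in\cA_F$ with $(\pi\otimes1)De_\gl\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $\gl+\nu=s(\gl+\mu)$. As $\gl$ is very general, $s$ fixes
$\ker\theta$, so it is the reflection in this hyperplane. Then $\theta$ has
constant sign on the interior of $\Gamma$, so that $\theta(\rho_Q)>0$. Since
$\theta(\gl+\mu)>0$, the first assertion follows. We have
$\theta(\nu)=-2c-\theta(\mu)$, and $\nu-\mu$ is orthogonal to $\ker\theta$. So
$|\nu|\leq|\mu|$ forces $c=0$.

(b) By (a) and Lemma \ref{l:filt}, $\pi$ is a well defined $\fg$-map. We first
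show that a differential operator maps $e_\gl$ to $e_{\gl+\mu}$. Apply
Corollary \ref{c:b} to a basis of $\Xi$ and its negative. It gives a constant
$C_0$, independent of $c\geq0$, such that we can pass from $e_{\gl+\nu}$ to
each of its neighbors in the lattice whenever $\theta(\nu)>C_0$. Multiplication
by $f^\gamma$ takes $e_\gl$ to $e_{\gl+\gamma}$, with $\gamma\in\Xi\cap\Gamma$
and $\theta(\gamma)$ as large as we like. If $C_X$ is large, $\gamma$ is joined
to $\mu$ by a lattice path on which $\theta>C_0$.

Thus there are $F_1$ and $D_1\in\cA_{F_1}$ such that
$\psi=(\pi\otimes1)D_1e_\gl$ is non-zero. It is a highest weight vector of
weight $\gl-\rho_Q$ in $\cM\otimes F_1$, where $\cM=\cM_{\gl+\mu}$. It remains
to replace $F_1$ by $F$.

If a root in $\bU$ is integral for $\gl+\mu+\rho_L$, its coroot restricts to a
positive multiple of $\theta$. Hence $\gl+\mu+\rho_L$ is regular and integrally
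dominant, if $C_X$ is large. Consequently $\cM$ and $\cM\otimes F$ are
injective in the parabolic category $\cal O$. The conclusion of Lemma
\ref{l:norm}(a) is Zariski open in $\gl$ and holds at $\gl_0$. It shows that
$\cM_\gl$ is a direct summand of $\cM\otimes F$. The surjection from
$U(\fg)\psi$ onto the socle of $\cM_\gl$ therefore extends to a $\fg$-map
$j:\cM\otimes F_1\to\cM\otimes F$.

The module $\cM$ is dual to a quotient of a dominant Verma module. Hence
$U(\fg)$ maps onto its algebra of ad-finite endomorphisms, see \cite{Ja}, 6.9.
Thus $j$ is given by an invariant element of $U(\fg)\otimes\Hom(F_1,F)$, and we
take $D=j\circ D_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:transl}]
Let $A$ be the local ring of $R$ at $\gl_0$. By Proposition \ref{p:U},
$\cU^\mu_A\otimes F^*$ embeds into $\cP^\mu_A\otimes F^*$, where the superscript
again indicates the shift of $\gl$ by $\mu$. The latter module has a finite
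filtration indexed by the $\bL$-types of $F$. For the left action, the quotient
with highest weight $\nu$ has infinitesimal character $\gl+\mu+\nu+\rho_L$. The
quotient for $\nu=-\mu$ is $\cP_A$.

By Lemma \ref{l:norm}(a), the center of $U(\fg)$ splits off a direct summand
$\cT$ of $\cU^\mu_A\otimes F^*$, corresponding to $\nu=-\mu$. The map
$\Phi_\mu$ vanishes on the complement. The $A$-module $\cT$ is projective, and
$\cT\otimes\K\simeq\cP_\K$ is simple. Hence
\begin{equation}\label{e:Phi}
\Phi_\mu:\cT\to\cU_A
\end{equation}
is injective, with torsion cokernel.

It suffices to show that (\ref{e:Phi}) is bijective. Indeed, $\cE_\gl(X)$ is
the space of $(\fg,H)$-maps $\cU_\gl\to C^\infty(G)$, so the asserted
isomorphism follows by specializing at $\gl_0$. Its inverse is given by
$\Phi_\mu^{-1}(1)$, which is $\bH$-invariant and therefore lies in
$\cA_{F^*}\otimes_\D A$.

A projective $A$-module is the intersection of its localizations at the primes
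of height one. So we need only prove surjectivity at the generic point of each
irreducible hypersurface $\cH$ through $\gl_0$. Call this assertion
$\Sigma(\cH,\mu)$. It is invariant under $W_X$. If the local ring of $\cH$
contains $R'$, both sides of (\ref{e:Phi}) become isomorphic to $\cP$ there. An
isomorphism between them is a multiple of $\Phi_\mu$, so $\Sigma(\cH,\mu)$
holds. We may therefore assume that $\cH=\{\theta=c\}$, with
$\theta\in\Theta$, $\theta(\mu)\geq C_X$ and $c\geq0$ rational. We call $\cH$
\emph{singular} if it is the fixed hyperplane of a reflection in $W_X$.

For $D\in\cA_F$ and general $z\in\D$, Lemma \ref{l:filt}(b) shows that
\begin{equation}\label{e:S}
S=\prod_{\nu\neq\mu}\bigl(z-z(\gl+\nu)\bigr)\,D
\end{equation}
belongs to $\cS_\mu$. The product is over the weights $\nu\in\Xi$ of $F^*$.

\smallskip\noindent{\it Transposition.}
Let $\cH$ be non-singular. We claim that $\Sigma(-\cH,-\mu)$ implies
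$\Sigma(\cH,\mu)$. If the former holds, the preimage of $1$ is invariant, by
injectivity. So there is $D'\in\cA_F$ such that $D'S_{-\mu}$ does not vanish
identically on $-\cH$. Fix a very general $\gl\in\cH$, and let
$D''\in\cA_{F^*}$ represent $S_{-\mu}(-\gl)$. Let $\zeta\in\D$ be the product
in (\ref{e:S}) at $\gl$. The norm argument in Lemma \ref{l:top}(a) does not use
the hypothesis on $\Gamma$, and shows that $\zeta(\gl+\mu)\neq0$ for general
$z$. By (\ref{e:transp}), $(D'\zeta^tD'')(-\gl)\neq0$. Transposing, we get
$(D''^{\,t}\zeta D'^{\,t})(\gl)\neq0$. Thus, if $S$ is defined by (\ref{e:S})
with $D=D'^{\,t}$, then $D''^{\,t}S$ is a unit along $\cH$. It lies in the image
of $\Phi_\mu$, and the claim follows.

\smallskip\noindent{\it Reduction to Proposition \ref{p:kostant}.}
Let $c>0$. By the claim we may assume that $\theta$ takes a positive value on
$\Gamma$. Then $\cH$ meets the interior of $\Gamma$. Let $c=0$. After applying
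$W_X$ we may assume that the dominant chamber contains a non-empty open subset
of $\cH\cap\fb^*$. We may again assume that $\theta$ takes a positive value on
$\Gamma$, by the claim if $\cH$ is non-singular, and by reflecting in $\cH$
otherwise. In all cases Lemma \ref{l:top} applies, and a non-empty open subset
of $\cH\cap\fb^*$ satisfies the hypotheses of Proposition \ref{p:kostant}.

Fix a very general $\gl$ in this subset. Take $D$ from Lemma \ref{l:top}(b) and
define $S$ by (\ref{e:S}). For $\gl'$ near $\gl$, project $De_{\gl'}$ to the
eigenvalues near $\gl+\mu$, and let $p(\gl')$ be the coefficient of the vector
(\ref{e:vec}) with $\nu=\mu$. Then $p$ is holomorphic and $p(\gl)\neq0$. By
Lemma \ref{l:top}(a), the same coefficient for $S(\gl)e_{\gl'}$ equals
$$
p(\gl')\prod_{\nu\neq\mu}\bigl(z(\gl'+\mu)-z(\gl+\nu)\bigr).
$$
Let $z$ be general. If $\cH$ is non-singular, this expression is non-zero at
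$\gl'=\gl$. If $\cH=\gs^\perp$ is singular, it vanishes to exactly first order
along $\gl'=\gl+t\gs$, since $\gl+\mu$ is regular. In both cases
$S(\gl)I_\gl\neq0$. By Proposition \ref{p:kostant}, $\Phi_\mu$ is surjective on
the fiber at $\gl$.

These $\gl$ are not covered by countably many proper subvarieties of $\cH$. So
for a Zariski dense set of them, $1$ has a preimage of bounded degree. Hence
$\Phi_\mu$ is surjective over the function field of $\cH$. Over the local ring
of $\cH$ its cokernel is cyclic and torsion, and so is killed by a power of
$\theta-c$. Therefore it is zero.
\end{proof}

\begin{rem}
For a Riemannian symmetric space the theorem can be deduced from the
bijectivity of the Poisson transform. For branching problems of Gross--Prasad
type, regions in which multiplicities are invariant under translation have been
studied by Kobayashi and Speh \cite{KS}.
\end{rem}\section{Cohomological induction}\label{s:coh}

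Let $\fe\subset\fb^*$ be the annihilator of $\fa_E$, and identify $\fa_E^*$
with its orthocomplement. The forms in $\Theta\setminus\fa_E$ divide $\fe$ into
finitely many open cones, which we call the \emph{chambers} of $\fe$. An
element $\chi\in\fa_E^*$ is called \emph{regular} if $\theta(\chi)\neq0$ for
all $\theta\in\Theta\cap\fa_E$. If $\fa_E=0$, then $\fe=\fb^*$ and $\chi=0$ is
regular. We fix a regular $\chi$.

If $\gl\in\fb^*_\C$ restricts to $i\chi$ on $\fa_E$, we denote by $L^2(X)_\gl$
the space of $K$-finite functions in $\cE_\gl(X)$ that are square integrable
modulo $A_E$. By finiteness of multiplicities \cite{KO}, it is a finite direct
sum of irreducible unitary modules, and it is moderate. By Lemma \ref{l:sym},
these spaces account for the discrete series twisted by $\chi$.

Let $\vartheta$ be the Cartan involution of $G$.

\begin{defi}\label{d:datum}
Let $\ch$ be a chamber of $\fe$. A \emph{datum} of type $\ch$, with parameter
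$\gl\in\fe+i\chi$, consists of the following.
\begin{enumerate}
\item[(a)] An inner automorphism of $\bG$ that carries $\bL$ to a
$\vartheta$-stable subgroup defined over $\R$, with real points $L_1$. We use
it to transport weights, and require that $\vartheta=1$ on $\fe$ and
$\vartheta\chi=-\chi$.
\item[(b)] A unitary character $\gs$ of $L_1$ with differential
$\gl-\rho(\fu)$.
\end{enumerate}
Here $P_1=M_1N_1$ is the real parabolic subgroup defined by $\chi$, and
$\fq=\fl_1+\fu$ is the $\vartheta$-stable parabolic subalgebra of $\fm_1$
defined by $\ch$. We put
$$
\pi(\fq,\gs)=\Ind_{P_1}^GA_\fq(\gs).
$$
\end{defi}

The cohomological induction $A_\fq$ is normalized as in \cite{KV}, so that
$\pi(\fq,\gs)$ has infinitesimal character $\gl+\rho_L$. If $\fa_E=0$, then
$\pi(\fq,\gs)=A_\fq(\gs)$. If $\Re\gl$ lies in the closure of $\ch$, then $\gs$
is in the weakly fair range, and $\pi(\fq,\gs)$ is unitary by \cite{V84},
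Thm.~7.1; it may be reducible or zero. Each $\nu\in\Xi\cap\fe$ defines a
unitary character $e^\nu$ of $L_1$.

\begin{lemma}\label{l:back}
Let $(\fq,\gs)$ be a datum of type $\ch$ with parameter $\gl$, and let
$(\gl,\mu)$ be outward, with $\mu\in\ch$. Then
$\pr_\gl(\pi(\fq,\gs e^\mu)\otimes F)\simeq\pi(\fq,\gs)$.
\end{lemma}

\begin{proof}
Filter $F$ by $(\fq+\fn_1)$-submodules with irreducible quotients. The tensor
identities for real and cohomological induction (\cite{KV}, Ch.~VII) express
the tensor product, through long exact sequences, in terms of the modules
induced from $\gs e^\mu$ times these quotients. The quotient with highest
weight $\nu$ contributes only the infinitesimal character
$\gl+\mu+\nu+\rho_L$. Now apply Lemma \ref{l:norm}(a).
\end{proof}

Call $\xi\in\Xi\cap\fe$ \emph{generic} if it lies in a chamber, and if every
element of $W\tau$ that fixes $\xi$ fixes $\fe$ pointwise. Only finitely many
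proper subspaces of $\fe$ are excluded.

\begin{lemma}\label{l:large}
Let $\gl\in\fe+i\chi$ and let $\xi\in\ch$ be generic. If $n$ is sufficiently
large, each irreducible submodule $V$ of $L^2(X)_{\gl+n\xi}$ is of the form
$\pi(\fq,\gs)$, for a datum of type $\ch$ with parameter $\gl+n\xi$.
\end{lemma}

\begin{rem}
This is essentially \cite{HO}, Thm.~1.5. We include the argument because the
roots that vanish on $\fe$ do not become large on $\gl+n\xi$.
\end{rem}

\begin{proof}
Put $\gl'=\gl+n\xi$ and $\Lambda=\gl'+\rho_L$. By \cite{Kn}, Thm.~16.10, we have
$V=\Ind_{P_1}^GV_1$, where $P_1$ is defined by a conjugate of $\chi=\Im\Lambda$
and $V_1$ is irreducible and unitary. Identify $\bT$ with the complexified
Cartan subgroup of the Langlands parameter of $V_1$, so that the differential of
the parameter becomes $\Lambda$. Then $\vartheta\in W\tau$ and
$\vartheta\chi=-\chi$. The matrix coefficients of $V_1$ are bounded, so
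$(1-\vartheta)\Re\Lambda$ is bounded in terms of $G$. Hence $\vartheta\xi=\xi$
for large $n$, and $\vartheta=1$ on $\fe$. We thus obtain $L_1$ and $\fq$ as in
Definition \ref{d:datum}, and $\Lambda$ is in the good range for $\fq$.

By induction in stages, the standard module of $V_1$ is cohomologically induced
from $L_1$. In the good range this induction is exact, and takes irreducible
modules to non-zero irreducible modules; see \cite{KV}, Chs.~VIII and XI. So
$V_1$ is induced from an irreducible module $\gs$ of $L_1$, with infinitesimal
character $\Lambda-\rho(\fu)$.

Suppose that $\gs$ is infinite dimensional. Then its translation to the wall of
some simple root of $\bL$ is non-zero. Let $F'$ be the dual of the
corresponding fundamental representation of $\fg$; here we pass to a finite
cover of $G$ if necessary. For large $n$, all terms in the filtration used for
Lemma \ref{l:back} are in the good range. So $V\otimes F'$ has a subquotient
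with singular infinitesimal character.

On the other hand, $V$ and $\cV(V)$ have the same annihilator in $U(\fg)$. By
Lemma \ref{l:filt}, $\cV(V)$ has a finite filtration whose quotients embed into
modules $\cM_{w\gl'}$, $w\in W_X$. Hence the infinitesimal characters of
$V\otimes F'$ have the form $w\gl'+\rho_L+\nu$, with $\nu$ an $\bL$-dominant
weight of $F'$. These are regular for large $n$, a contradiction.

Thus $\gs$ is finite dimensional. In view of its infinitesimal character it is
trivial on $[\fl_1,\fl_1]$. The group $L_1$ is generated by the corresponding
analytic subgroup and an abelian Cartan subgroup, so $\gs$ is a character. It
is unitary since its differential is imaginary.
\end{proof}

\section{The discrete series}\label{s:ds}

\begin{lemma}\label{l:out}
Let $\gl$ restrict to $i\chi$, and let $(\gl,\mu)$ be outward, with
$\mu\in\fe$. For $D\in\cA_F$, the part of $D\,L^2(X)_\gl$ with generalized
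parameter $\gl+\mu$ is square integrable modulo $A_E$. In particular,
$S_\mu(\gl)$ defines an embedding
\begin{equation}\label{e:emb}
L^2(X)_\gl\to\pr_\gl\bigl(L^2(X)_{\gl+\mu}\otimes F\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The torus $A_E$ acts semisimply on $\cA_F$, so the part in question transforms
under $A_E$ by the same character as $L^2(X)_\gl$. By Lemmas \ref{l:exp} and
\ref{l:norm}(b), each of its exponents is $\preceq w(\gl+\mu)|_{\fa_X}$, for
some $w\in W_X$ such that $\Re w\gl$ is negative on $\cC\setminus\fa_E$. The
generators of $\cC$ belong to $\Theta$, and $(w\gl,w\mu)$ is outward. Hence
$w\mu$ is negative there as well, and (A3) applies. The injectivity follows
from Theorem \ref{t:transl}.
\end{proof}

\begin{prop}\label{p:reg}
Let $\gl$ restrict to $i\chi$, and assume that $L^2(X)_\gl\neq0$.
\begin{enumerate}
\item[(a)] There is $w_0\in W_X$ with $w_0=\tau$ on $\fe$, and
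$\gl\in\fe+i\chi$.
\item[(b)] The stabilizer of $\gl$ in $W_X$ is trivial.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a generic $\xi$ in a chamber whose closure contains $\Re\gl$. Since
$\chi$ is regular, $(\gl,n\xi)$ is outward for large $n$. By (\ref{e:emb}),
$L^2(X)_{\gl+n\xi}\neq0$.

(a) By Lemma \ref{l:sym} there is $w_0\in W_X$ with
$\tau(\bar\gl+n\xi)=w_0(\gl+n\xi)$ for infinitely many $n$. Thus
$\tau\xi=w_0\xi$, so that $\tau=w_0$ on $\fe$. Moreover,
$-\tau\,\Im\gl=w_0\,\Im\gl$. Therefore the component of $\Im\gl$ in $\fe$ is
zero.

(b) Put $\mu=n\xi$. A non-trivial stabilizer contains a reflection $s$; let
$\theta$ be an equation of its fixed hyperplane. Let $s$ act on the factor $R$
of $\cA_F\otimes_\D R$. Then $D=(S_\mu-sS_\mu)/\theta$ belongs to this module.
With $\kappa$ as the variable, we have
$$
\bigl(z-z(\kappa+\mu)\bigr)D(\kappa)
=\frac{z(\kappa+\mu)-z(s\kappa+\mu)}{\theta(\kappa)}\,(sS_\mu)(\kappa)
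\qquad(z\in\D).
$$
At $\kappa=\gl$ the right-hand side is a multiple of $S_\mu(\gl)$. For suitable
$z$ it is a non-zero multiple, because $\gl+\mu$ is regular. Now $S_\mu(\gl)$
is injective. Hence $D(\gl)L^2(X)_\gl$ lies in the generalized eigenspace with
parameter $\gl+\mu$, but not in the eigenspace. This contradicts Lemmas
\ref{l:out} and \ref{l:sym}.
\end{proof}

\begin{prop}\label{p:in}
Let $\gl\in\fe+i\chi$ have trivial stabilizer in $W_X$, and let $(\gl,\mu)$ be
outward, with $\mu\in\ch$. Assume that $L^2(X)_{\gl+\mu}$ is a direct sum of
modules $\pi(\fq_j,\gs_je^\mu)$, for data $(\fq_j,\gs_j)$ of type $\ch$ with
parameter $\gl$. Then (\ref{e:emb}) is bijective, and
$L^2(X)_\gl\simeq\bigoplus_j\pi(\fq_j,\gs_j)$.
\end{prop}

\begin{proof}
By Lemma \ref{l:back}, the right-hand side of (\ref{e:emb}) is the asserted
direct sum. In particular it is semisimple. We may assume that it is non-zero,
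so that Proposition \ref{p:reg}(a) provides an element $w_0$. Let
$V\subset\cE_\gl(X)$ be the preimage of an irreducible submodule under the
isomorphism of Theorem \ref{t:transl}. We must show that $V$ is square
integrable modulo $A_E$.

Apply Lemmas \ref{l:exp} and \ref{l:norm}(b) to the inverse operator. They show
that $V$ is moderate, and that each of its exponents is $\preceq w\gl|_{\fa_X}$
for some $w$ such that $\Re w(\gl+\mu)$ is negative on $\cC\setminus\fa_E$. As
the pair is outward, $\Re w\gl\leq0$ on $\cC$. Thus $V$ is tempered on $X$.

Suppose that $V$ is not square integrable modulo $A_E$. By the tempered
embedding theorem, \cite{KKS}, \S9, there are a base point and an
$x\in\cC\setminus\fa_E$ such that a non-zero leading term of $V$ along $x$ is
square integrable on $X_x$, modulo the edge of $X_x$. We may take $x$ in the
orthocomplement of $\fa_E$. Let $\kappa$ be a parameter for $X_x$ that occurs in
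this leading term. Leading terms are compatible with the action of $\D$, so
that $\kappa\in W_X\gl$. By Lemma \ref{l:sym} for $X_x$, we have
$\tau\bar\kappa=w_1\kappa$ with $w_1\in W_{X_x}$. Hence $w_1^{-1}w_0$ fixes
$\Re\kappa\in\fe$, and therefore fixes $\kappa$. But $w_1x=x$ and $w_0x=-x$, so
that $w_1^{-1}w_0\neq1$. This contradicts the regularity of $\gl$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{t:main}
Let $X$ be a unimodular real form of a spherical homogeneous variety, and let
$\chi\in\fa_E^*$ be regular.
\begin{enumerate}
\item[(a)] Let $\gl\in\fb^*_\C$ restrict to $i\chi$, and assume that
$L^2(X)_\gl\neq0$. Then $\gl\in\fe+i\chi$, the stabilizer of $\gl$ in $W_X$ is
trivial, and $2\,\Re\gl$ is a character of $\bT$. In particular, these $\gl$
lie in finitely many cosets of $\Xi\cap\fe$.
\item[(b)] Let $\ch$ be a chamber of $\fe$ and let $\gl_0\in\fe+i\chi$. There
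is a finite, possibly empty, family of data $(\fq_j,\gs_j)$ of type $\ch$ with
parameter $\gl_0$, such that
$$
L^2(X)_{\gl_0+\nu}\simeq\bigoplus_j\pi(\fq_j,\gs_je^\nu)
$$
for every $\nu\in\Xi\cap\fe$ for which $\Re\gl_0+\nu$ lies in the closure of
$\ch$ and has trivial stabilizer in $W_X$.
\end{enumerate}
\end{thm}

\begin{rem}
For symmetric spaces this is due to Oshima and Matsuki \cite{OM}, who also
determine the $\fq_j$. The existence of a lattice containing $\Re\gl$, and the
reality of $\gl$ for $\fa_E=0$, are due to \cite{KKOS}.

Let $\fa_E=0$. By \cite{HO}, Thm.~1.3, the elliptic orbits attached to the
families in (b) lie in the closure of $G\cdot i\fh_\R^\perp$. Thus, for
spherical spaces, the theorem gives Kobayashi's conjecture that the discrete
series consists of quantizations of elliptic orbits, in the form where limits
of orbits meeting $i\fh_\R^\perp$ and weakly fair parameters are admitted.
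\end{rem}

\begin{proof}
(b) Fix a generic $\xi\in\ch$ and put $\gl_n=\gl_0+n\xi$. Fix a large $m$. By
Lemma \ref{l:large},
$$
L^2(X)_{\gl_m}\simeq\bigoplus_j\pi(\fq_j,\gs_je^{m\xi})
$$
for data $(\fq_j,\gs_j)$ with parameter $\gl_0$. Let $n-m$ be large. By Lemma
\ref{l:large} and Proposition \ref{p:in}, translation from $\gl_n$ to $\gl_m$
takes $L^2(X)_{\gl_n}$ to $L^2(X)_{\gl_m}$. By Lemma \ref{l:back}, it takes
$\bigoplus_j\pi(\fq_j,\gs_je^{n\xi})$ to the same module. The infinitesimal
characters $\gl_n+\rho_L$ and $\gl_m+\rho_L$ are regular, with the same positive
integral roots. So this translation is an equivalence of categories, and
$$
L^2(X)_{\gl_n}\simeq\bigoplus_j\pi(\fq_j,\gs_je^{n\xi})
$$
for all large $n$. If $\nu$ is as in the theorem, then $(\gl_0+\nu,n\xi-\nu)$ is
outward for large $n$. The assertion now follows from Proposition \ref{p:in}.

(a) By Proposition \ref{p:reg}, only the integrality remains. By (b), $\gl$ is
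the parameter of a datum $(\fq,\gs)$. Take a $\vartheta$-stable Cartan subgroup
of $L_1$. On the identity component of its compact part, $\gs$ agrees with an
algebraic character $\gamma$. Hence
$2\,\Re\gl=\gamma+\vartheta\gamma+2\rho(\fu)$.
\end{proof}

\section{The Plancherel spectrum}\label{s:planch}

In this last section we assume that $H=\bH(\R)$.

\begin{thm}\label{t:planch}
For the Plancherel measure of $L^2(X)$, almost every representation is a direct
summand of a module
$$
\Ind_{P_1}^GA_\fq(\gs).
$$
Here $\gs$ is a unitary character, in the weakly fair range, of a real form of
the Levi subgroup $\bL$, and $d\gs+\rho(\fu)$ corresponds to an element of
$\fb^*_\C$. Every representation in the support of $L^2(X)$ is a limit of such
summands.
\end{thm}

\begin{proof}
By \cite{DKKS}, \S11, the representation $L^2(X)$ is a quotient of a finite
direct sum of representations
$$
\int_{\fa_E(Y)^*}^\oplus L^2(Y,\chi)_{\rm d}\,d\chi .
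$$
Here $Y$ runs through real forms of boundary degenerations of $X$, the subscript
indicates the discrete part, and $d\chi$ is Lebesgue measure. Each $Y$
satisfies our assumptions, with the same $\bL$ and $\fb^*$. Almost every $\chi$
is regular for $Y$. Now apply Theorem \ref{t:main} to $Y$.
\end{proof}

\begin{rem}
For spherical spaces this answers Question~2 of \cite{HO}, with the weakly fair
range in place of the fair range. Representations of the above form are
associated with Arthur parameters whose restriction to ${\rm SL}_2$ is principal
in the dual group of $\bL$; compare \cite{AJ} and \cite{AIMV}. This is the
${\rm SL}_2$-type predicted by \cite{SV}, Conj.~16.2.2. That conjecture also
asserts that the parameters factor through the dual group of $X$, which we have
not proved.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AIMV} J.~Adams, A.~Ionov, L.~Mason-Brown and D.~Vogan, The unitarity of
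Arthur packets for real reductive groups, arXiv:2606.01609.
\bibitem{AJ} J.~Adams and J.~Johnson, Endoscopic groups and packets of
non-tempered representations, Compositio Math. 64 (1987).
\bibitem{Ag} S.~Agmon, Lectures on exponential decay of solutions of
second-order elliptic equations, Princeton Univ. Press, 1982.
\bibitem{BS} E.P.~van den Ban and H.~Schlichtkrull, The Plancherel decomposition
for a reductive symmetric space I. Spherical functions, Invent. Math. 161
(2005).
\bibitem{BB} A.~Beilinson and J.~Bernstein, Localisation de $\fg$-modules,
C. R. Acad. Sci. Paris 292 (1981).
\bibitem{DKKS} P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull, Plancherel
theory for real spherical spaces: construction of the Bernstein morphisms,
J. Amer. Math. Soc. 34 (2021).
\bibitem{DKS} P.~Delorme, B.~Kr\"otz and S.~Souaifi, The constant term of
tempered functions on a real spherical space, Int. Math. Res. Not. (2022).
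\bibitem{FJ} M.~Flensted-Jensen, Discrete series for semisimple symmetric
spaces, Ann. of Math. 111 (1980).
\bibitem{GG} W.T.~Gan and R.~Gomez, A conjecture of Sakellaridis--Venkatesh on
the unitary spectrum of spherical varieties, arXiv:1111.6694.
\bibitem{Gy} A.~Gyoja, Bernstein--Sato's polynomial for several analytic
functions, J. Math. Kyoto Univ. 33 (1993).
\bibitem{HO} B.~Harris and Y.~Oshima, On the asymptotic support of Plancherel
measures for homogeneous spaces, arXiv:2201.11293.
\bibitem{He} S.~Helgason, A duality for symmetric spaces with applications to
group representations II, Adv. Math. 22 (1976).
\bibitem{Ja} J.C.~Jantzen, Einh\"ullende Algebren halbeinfacher Lie-Algebren,
Springer, 1983.
\bibitem{Ka} M.~Kashiwara, Regular holonomic $\cal D$-modules and distributions
on complex manifolds, Adv. Stud. Pure Math. 8 (1986).
\bibitem{Kn} A.W.~Knapp, Representation theory of semisimple groups, Princeton
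Univ. Press, 1986.
\bibitem{KV} A.W.~Knapp and D.A.~Vogan, Cohomological induction and unitary
representations, Princeton Univ. Press, 1995.
\bibitem{K90} F.~Knop, Weylgruppe und Momentabbildung, Invent. Math. 99 (1990).
\bibitem{K94a} F.~Knop, The asymptotic behavior of invariant collective motion,
Invent. Math. 116 (1994).
\bibitem{K94b} F.~Knop, A Harish-Chandra homomorphism for reductive group
actions, Ann. of Math. 140 (1994).
\bibitem{KKSS1} F.~Knop, B.~Kr\"otz, E.~Sayag and H.~Schlichtkrull, Simple
compactifications and polar decomposition of homogeneous real spherical spaces,
Selecta Math. 21 (2015).
\bibitem{KKSS2} F.~Knop, B.~Kr\"otz, E.~Sayag and H.~Schlichtkrull, Volume
growth, temperedness and integrability of matrix coefficients on a real
spherical space, J. Funct. Anal. 271 (2016).
\bibitem{KKS} F.~Knop, B.~Kr\"otz and H.~Schlichtkrull, The tempered spectrum of
a real spherical space, Acta Math. 218 (2017).
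\bibitem{Ko94} T.~Kobayashi, Discrete decomposability of the restriction of
$A_\fq(\gl)$ with respect to reductive subgroups and its applications, Invent.
Math. 117 (1994).
\bibitem{Ko22} T.~Kobayashi, Conjectures on reductive homogeneous spaces,
arXiv:2204.08854.
\bibitem{KO} T.~Kobayashi and T.~Oshima, Finite multiplicity theorems for
induction and restriction, Adv. Math. 248 (2013).
\bibitem{KS} T.~Kobayashi and B.~Speh, How does the restriction of
representations change under translations?, preprint, 2025.
\bibitem{Kos} B.~Kostant, On the existence and irreducibility of certain series
of representations, Bull. Amer. Math. Soc. 75 (1969).
\bibitem{KKOS} B.~Kr\"otz, J.J.~Kuit, E.M.~Opdam and H.~Schlichtkrull, The
infinitesimal characters of discrete series for real spherical spaces, Geom.
Funct. Anal. 30 (2020).
\bibitem{KKOS2} B.~Kr\"otz, J.J.~Kuit, E.M.~Opdam and H.~Schlichtkrull,
Ellipticity and discrete series, J. Reine Angew. Math. 782 (2022).
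\bibitem{Op} E.M.~Opdam, Some applications of hypergeometric shift operators,
Invent. Math. 98 (1989).
\bibitem{OM} T.~Oshima and T.~Matsuki, A description of discrete series for
semisimple symmetric spaces, Adv. Stud. Pure Math. 4 (1984).
\bibitem{Sa} C.~Sabbah, Proximit\'e \'evanescente II, Compositio Math. 64
(1987).
\bibitem{SV} Y.~Sakellaridis and A.~Venkatesh, Periods and harmonic analysis on
spherical varieties, Ast\'erisque 396 (2017).
\bibitem{SchV} W.~Schmid and K.~Vilonen, Hodge theory and unitary
representations of reductive Lie groups, in: Frontiers of mathematical
sciences, Int. Press, 2011.
\bibitem{V84} D.A.~Vogan, Unitarizability of certain series of representations,
Ann. of Math. 120 (1984).
\bibitem{V88} D.A.~Vogan, Irreducibility of discrete series representations for
semisimple symmetric spaces, Adv. Stud. Pure Math. 14 (1988).
\end{thebibliography}
\end{document}
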